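\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{openproblem}{Open Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\spec}{sp}

\begin{document}

\title[Kadison's problem on finite spectra]{A finitely generated self-adjoint operator algebra with finite spectra need not be finite-dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1967 Kadison asked whether a finitely generated self-adjoint algebra of Hilbert space operators is finite-dimensional if all its self-adjoint elements have finite spectrum. We construct a simple algebra, generated by four projections, which shows that the answer is no. We also prove that every algebra of countable dimension with this spectral property is a corner of a finitely generated one.
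\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All Hilbert spaces in this paper are complex. We write $B(\cH)$ for the algebra of bounded operators on $\cH$, $\spec(T)$ for the spectrum of $T\in B(\cH)$, and $1$ for any identity operator. The algebra of complex $r\times r$ matrices is $M_r$, its matrix units are $E_{st}$, and $\NN=\{1,2,\ldots\}$.

A \emph{self-adjoint operator algebra} is a complex $*$-subalgebra $\cA\subseteq B(\cH)$ containing $1$. It need not be closed in any topology, and generation is always meant algebraically. We say that $\cA$ \emph{has finite spectra} if $\spec(T)$ is finite for every $T=T^*\in\cA$.

Suppose that $\cA$ has finite spectra. Every function of a self-adjoint element is then a polynomial in that element, so $\cA$ is spanned by its projections. Put $g(0)=0$ and $g(t)=1/t$ for $t>0$. For $x\in\cA$ we have
\[
xyx=x,\qquad\text{where } y=g(x^*x)x^*\in\cA .
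\]
Thus $\cA$ is von Neumann regular, and it contains $x^{-1}$ whenever $x$ is invertible in $B(\cH)$. If $\cA$ has countable dimension, the uncountably many resolvents $(z-x)^{-1}$ are linearly dependent, so $x$ is a root of a nonzero polynomial. Hence $\cA$ is an \emph{algebraic} algebra. This argument goes back to Amitsur \cite{Amitsur}. Algebras with finite spectra were studied by Sz\H{u}cs and Tak\'acs \cite{ST} and by Mori \cite{Mori}, who calls them $R^*$-algebras.

The Kurosh problem asks whether finitely generated algebraic algebras are finite-dimensional. Kaplansky \cite{Kaplansky} proved that they are if they satisfy a polynomial identity. Golod \cite{Golod} found a nil counterexample, Bell and Small \cite{BS} found a primitive one, and a countable division ring has recently been added to the list \cite{OpenAI}. These constructions do not produce self-adjoint operator algebras. For instance, no nonzero self-adjoint operator is nilpotent, and the only algebraic division algebra over $\CC$ is $\CC$.

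Our argument has a loose parallel in the counterexample of Liang, Yan, Yang and Zhi \cite{LYYZ} to a question of Klep and Schweighofer. They separate a spectral condition from an algebraic one by two devices. Exchanging the factors of $x^*x$ changes the polynomial but not its norm, and comparing the lengths of words shows which terms cannot cancel. Lemma \ref{lem:dark} below has a step resembling each. An exchange of factors moves a resolvent into a Clifford algebra. A comparison of word lengths there shows that the resolvent does not connect certain vectors, although the algebra does.

We borrow from several sources. The use of anticommuting variables against matrices of a fixed size recalls Rosset's proof of the Amitsur--Levitzki theorem \cite{Rosset}. The recursive definition of our fourth generator is modelled on Grigorchuk's torsion group \cite{Grigorchuk} and on the related algebras of Bartholdi \cite{Bartholdi}.

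\section{A negative answer to Kadison's open problem}

The following analogue of the Burnside problem is on Kadison's 1967 list of problems on von Neumann algebras; see the annotated version by Ge \cite{Ge}.

\begin{openproblem}
\cite{Ge} Let $\cA$ be a finitely generated self-adjoint operator algebra. Does condition $(a)$ imply condition $(b)$?
\begin{enumerate}
\item[$(a)$] Every self-adjoint operator in $\cA$ has finite spectrum.
\item[$(b)$] The algebra $\cA$ is finite-dimensional.
\end{enumerate}
\end{openproblem}

The answer is yes for commutative $\cA$, which is generated by finitely many commuting projections. By Kaplansky's theorem it is yes whenever $\cA$ satisfies a polynomial identity. Mori \cite[Question 9.1]{Mori} raised the problem again by asking whether every $R^*$-algebra is locally finite-dimensional. A counterexample to Mori's question was announced in \cite{Herrmann}, but it was withdrawn. Kadison's problem and $R^*$-algebras are also the subject of the recent preprint \cite{YHF}, whose text we have not been able to consult. Nothing from it is used here.

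Our example is assembled from finite-dimensional blocks, one for each $r\in\NN$. Fix $r$ and put
\[
l=r^2+1,\qquad n=4l,\qquad m=2n .
\]
Let $\Lambda=(\CC^2)^{\otimes n}$, with its standard orthonormal basis $\xi_w$ indexed by the words $w\in\{0,1\}^n$. In terms of the Pauli matrices, the Jordan--Wigner operators on $\Lambda$ are
\[
\gamma_{2j-1}=\sigma_z^{\otimes(j-1)}\otimes\sigma_x\otimes1,\qquad
\gamma_{2j}=\sigma_z^{\otimes(j-1)}\otimes\sigma_y\otimes1\qquad(1\le j\le n).
\]
They are self-adjoint, generate $B(\Lambda)$, and satisfy
\begin{equation}\label{clifford}
\gamma_s^2=1,\qquad \gamma_s\gamma_t=-\gamma_t\gamma_s\quad(s\ne t).
\end{equation}
Each $\gamma_s$ sends $\xi_w$ to a multiple of some $\xi_{w'}$, where $w'$ differs from $w$ in exactly one letter.

On $\cF=\CC^m\otimes\Lambda$ consider the operator
\[
c=\frac1{3m+2}\sum_{s=1}^mE_{ss}\otimes(3s+\gamma_s).
\]
Its $2m$ eigenvalues $(3s\pm1)/(3m+2)$ are distinct and lie in $(0,1)$. Hence the polynomials in $c$, with or without constant term, form the algebra
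\[
\cC=\Span\{E_{ss}\otimes1,\ E_{ss}\otimes\gamma_s \mid 1\le s\le m\}.
\]
Let $\cE=\cF\oplus\cF$ and $\omega=m^{-1/2}(1,\ldots,1)^T\in\CC^m$. Define an isometry $J:\Lambda\to\cE$ by $J\xi=(\omega\otimes\xi,0)$. We use three projections on $\cE$, the first two in the normal form of Halmos \cite{Halmos}:
\begin{equation}\label{threep}
p_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
p_2=\begin{pmatrix}c&\sqrt{c(1-c)}\\ \sqrt{c(1-c)}&1-c\end{pmatrix},\qquad
p_3=JJ^* .
\end{equation}
For $1\le i\le5$, let $w_i$ be the word made of $(i-1)l$ ones followed by $(5-i)l$ zeros. Any two of these five words differ in more than $r^2$ letters. Put $v_i=J\xi_{w_i}$, and let $e_i\in B(\cE)$ be the projection onto $\CC v_i$.

\begin{example}\label{ex:main}
Start with $r_1=1$. Given $r_k$, let $\cE_k$, $p_i^{(k)}$, $v_i^{(k)}$, $e_i^{(k)}$ be the objects just defined for $r=r_k$, and put $r_{k+1}=r_k\dim\cE_k$. Let
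\[
\cH_k=\cE_k\otimes\cE_{k+1}\otimes\cdots
\]
be the infinite tensor product along the unit vectors $v_5^{(j)}$. It is the closed span of the elementary tensors whose factor in $\cE_j$ is $v_5^{(j)}$ for all large $j$. We identify $\cE_1\otimes\cdots\otimes\cE_{k-1}$ with $\CC^{r_k}$, so that
\[
\cH_k=\cE_k\otimes\cH_{k+1},\qquad \cH_1=\CC^{r_k}\otimes\cH_k .
\]
Define operators on $\cH_k$ by $P_i^{(k)}=p_i^{(k)}\otimes1$ for $i=1,2,3$, and
\begin{equation}\label{spine}
P_4^{(k)}=\sum_{j=k}^\infty\ \sum_{i=1}^3 e_4^{(k)}\otimes\cdots\otimes e_4^{(j-1)}\otimes e_i^{(j)}\otimes P_i^{(j+1)} .
\end{equation}
For $j=k$ there are no factors $e_4$. The summands are mutually orthogonal projections, so the series converges strongly to a projection. It satisfies
\begin{equation}\label{rec}
P_4^{(k)}=\sum_{i=1}^4e_i^{(k)}\otimes P_i^{(k+1)} .
\end{equation}
Let $\cA\subseteq B(\cH_1)$ be the self-adjoint operator algebra generated by the four projections $P_1^{(1)},\ldots,P_4^{(1)}$.
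\end{example}

\begin{thm}\label{thm:main}
The algebra $\cA$ of Example \ref{ex:main} has finite spectra and is infinite-dimensional. Thus the problems of Kadison and Mori both have a negative answer. Moreover, $\cA$ is simple and is generated by two self-adjoint operators.
\end{thm}

The number two is optimal, because one self-adjoint operator with finite spectrum generates a finite-dimensional algebra. The proof needs three facts about a single block, so we fix $r$ again and drop the index $k$.

\begin{lem}\label{lem:gen}
The projections $p_1,p_2,p_3$ generate $B(\cE)$.
\end{lem}

\begin{proof}
The algebra they generate contains $p_1p_2p_1=c\oplus0$, and hence $\cC\oplus0$. We have $p_3=(\omega\omega^*\otimes1)\oplus0$ and $E_{ss}\,\omega\omega^*E_{tt}=m^{-1}E_{st}$. So the algebra contains $(M_m\otimes1)\oplus0$. Since the $\gamma_s$ generate $B(\Lambda)$, it contains $B(\cF)\oplus0$. Finally, it contains $p_1p_2-p_1p_2p_1$ and its adjoint. Their only nonzero entries are the two off-diagonal entries of $p_2$, which are invertible. This gives all of $B(\cF\oplus\cF)$.
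\end{proof}

In particular, polynomials in $p_1,p_2,p_3$ can move any $v_j$ to any $v_i$. The powers of a single linear expression with coefficients in $M_r$ cannot.

\begin{lem}\label{lem:dark}
Let $A_0,\ldots,A_3\in M_r$ be self-adjoint, and put
\begin{equation}\label{pencil}
H=A_0\otimes1+A_1\otimes p_1+A_2\otimes p_2+A_3\otimes p_3\in B(\CC^r\otimes\cE).
\end{equation}
Then $(1\otimes e_i)H^d(1\otimes e_j)=0$ for all $i\ne j$ and all integers $d\ge0$.
\end{lem}

\begin{proof}
Write $V=1\otimes J$ and $A=A_3\otimes1\in B(\CC^r\otimes\Lambda)$. By (\ref{threep}),
\[
H=H_0+VAV^*,\qquad H_0\in M_r\otimes M_2(\cC).
\]
Fix $z\in\CC$ with $|z|>\|H_0\|+\|A\|$. The resolvent $R=(z-H_0)^{-1}$ also lies in the finite-dimensional unital algebra $M_r\otimes M_2(\cC)$. Since
\[
J^*M_2(\cC)J=\Span\{1,\gamma_1,\ldots,\gamma_m\},
\]
its compression has the form
\[
G=V^*RV=G_0\otimes1+\sum_{a,b=1}^rE_{ab}\otimes g_{ab},
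\]
with $G_0\in M_r$ and $g_{ab}\in\Span\{\gamma_1,\ldots,\gamma_m\}$.

Let $\cD\subseteq B(\Lambda)$ be the unital algebra generated by the $r^2$ operators $g_{ab}$. By (\ref{clifford}), the square of each $g_{ab}$ is a scalar, and so is the anticommutator of any two of them. Hence $\cD$ is spanned by products in which each $g_{ab}$ occurs at most once. Every element of $\cD$ is therefore a linear combination of words of length at most $r^2$ in $\gamma_1,\ldots,\gamma_m$. Such a word changes at most $r^2$ letters of $w_j$, so
\begin{equation}\label{short}
\langle D\xi_{w_j},\xi_{w_i}\rangle=0\qquad(D\in\cD,\ i\ne j).
\end{equation}

Now put $x=RVA$ and $y=V^*$. Then $\|x\|\,\|y\|<1$, $z-H=(z-H_0)(1-xy)$ and $yx=GA$. We exchange the two factors by means of the identity $y(1-xy)^{-1}=(1-yx)^{-1}y$, and obtain
\[
V^*(z-H)^{-1}V=y(1-xy)^{-1}RV=(1-GA)^{-1}G\in M_r\otimes\cD .
\]
Since $v_i=J\xi_{w_i}$, equation (\ref{short}) gives
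\[
(1\otimes e_i)(z-H)^{-1}(1\otimes e_j)=0\qquad(i\ne j).
\]
The algebra $\cD$ depends on $z$, but this last equation holds for all large $|z|$. Expanding it in powers of $1/z$ proves the lemma.
\end{proof}

It follows that perturbations of $H$ supported at different vectors $v_i$ do not interact.

\begin{lem}\label{lem:split}
Let $H$ be as in (\ref{pencil}) and let $\cH$ be a Hilbert space. Let $T_1,\ldots,T_5$ be bounded self-adjoint operators on $\CC^r\otimes\cE\otimes\cH$ such that
\[
T_i=(1\otimes e_i\otimes1)\,T_i\,(1\otimes e_i\otimes1).
\]
Then
\[
\spec\Big(H\otimes1+\sum_{i=1}^5T_i\Big)\subseteq\spec(H)\cup\bigcup_{i=1}^5\spec(H\otimes1+T_i).
\]
\end{lem}

\begin{proof}
Let $K_i$ be the span of the subspaces $H^d(\CC^r\otimes v_i)$ for $d\ge0$. Since $H=H^*$, Lemma \ref{lem:dark} shows that $K_1,\ldots,K_5$ are mutually orthogonal. Let $K_0$ be the orthogonal complement of their sum. All six subspaces reduce $H$. The operator $T_i$ has its range in $K_i\otimes\cH$ and vanishes on $K_j\otimes\cH$ for $j\ne i$. Thus $H\otimes1+\sum_iT_i$ is the orthogonal sum of the restriction of $H\otimes1$ to $K_0\otimes\cH$ and the restrictions of $H\otimes1+T_i$ to $K_i\otimes\cH$. Each of these is a restriction to a reducing subspace, and the inclusion follows.
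\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin by describing the elements of $\cA$. Put
\[
S_k=\Span\{1,P_1^{(k)},\ldots,P_4^{(k)}\},\qquad L_k=M_{r_k}\otimes S_k\subseteq B(\cH_1).
\]
We claim that
\begin{equation}\label{union}
\cA=\bigcup_{k\ge1}L_k .
\end{equation}
By (\ref{rec}), the space $B(\cE_k)\otimes S_{k+1}$ contains $S_k$. It is stable under left and right multiplication by $P_1^{(k)},P_2^{(k)},P_3^{(k)}$, because these act on $\cE_k$ only. The one remaining product of two spanning elements of $S_k$ is $P_4^{(k)}P_4^{(k)}=P_4^{(k)}$. Therefore $S_kS_k\subseteq B(\cE_k)\otimes S_{k+1}$, and
\begin{equation}\label{product}
L_k\subseteq L_kL_k\subseteq L_{k+1}.
\end{equation}
So the union in (\ref{union}) is an algebra, and it contains $\cA$.

For the other inclusion, note that $L_1\subseteq\cA$, and suppose that $L_k\subseteq\cA$. Lemma \ref{lem:gen} gives $M_{r_{k+1}}\otimes1\subseteq\cA$. Multiplying $1\otimes P_4^{(k)}$ by $1\otimes e_i^{(k)}\otimes1$, we get
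\[
1\otimes e_i^{(k)}\otimes P_i^{(k+1)}\in\cA\qquad(1\le i\le4).
\]
The nonzero matrix $1\otimes e_i^{(k)}$ generates $M_{r_{k+1}}$ as an ideal, so $L_{k+1}\subseteq\cA$. This proves (\ref{union}). In particular $\cA$ contains $M_{r_k}\otimes1$ for every $k$, and condition $(b)$ fails.

Next we verify condition $(a)$. Let $T=T^*\in\cA$. By (\ref{union}) there are $k\in\NN$ and $A_0,\ldots,A_4\in M_{r_k}$ with
\[
T=A_0\otimes1+\sum_{i=1}^4A_i\otimes P_i^{(k)} .
\]
After averaging this equation with its adjoint, we may take every $A_i$ self-adjoint. Let $H$ be the matrix (\ref{pencil}) for the block $\cE_k$, which was built for $r=r_k$. By (\ref{rec}),
\[
T=H\otimes1+\sum_{i=1}^4T_i,\qquad T_i=A_4\otimes e_i^{(k)}\otimes P_i^{(k+1)} .
\]
Since $P_i^{(k+1)}$ is a projection, we have the orthogonal decomposition
\[
H\otimes1+T_i=H\otimes\big(1-P_i^{(k+1)}\big)+\big(H+A_4\otimes e_i^{(k)}\big)\otimes P_i^{(k+1)} .
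\]
Lemma \ref{lem:split}, with $T_5=0$, now yields
\begin{equation}\label{bound}
\spec(T)\subseteq\spec(H)\cup\bigcup_{i=1}^4\spec\big(H+A_4\otimes e_i^{(k)}\big).
\end{equation}
The right-hand side consists of the eigenvalues of five matrices, so $\spec(T)$ is finite.

To prove that $\cA$ is simple, let $0\ne T\in L_k$. For $j\ge k$ put
\[
Q_j=1\otimes e_4^{(k)}\otimes\cdots\otimes e_4^{(j)}\otimes1\in\cA .
\]
These projections tend strongly to $0$, because $e_4^{(j)}v_5^{(j)}=0$. Hence $T(1-Q_j)\ne0$ for some $j$. Multiplication by $1-Q_j$ removes from (\ref{spine}) all summands of index greater than $j$, so $T(1-Q_j)\in M_{r_{j+2}}\otimes1$. The ideal generated by $T$ thus contains a nonzero element of this matrix algebra, and therefore contains $1$.

It remains to find two self-adjoint generators. Let $N=\dim\cE_1$, and choose an orthonormal basis of $\cE_1$ in which $e_i^{(1)}=E_{ii}$ for $i\le4$. Put
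\[
X_1=\sum_{s=1}^N2s\,E_{ss}\otimes1+P_4^{(1)},\qquad
X_2=\sum_{s=1}^{N-1}(E_{s,s+1}+E_{s+1,s})\otimes1 .
\]
Both lie in $\cA$. By (\ref{rec}), $X_1$ is block diagonal, and its $s$th block has spectrum in $\{2s,2s+1\}$. So each $E_{ss}\otimes1$ is a polynomial in $X_1$, and so is $P_4^{(1)}$. Together with $X_2$, the operators $E_{ss}\otimes1$ generate $M_N\otimes1$, which contains the other three generators of $\cA$.
\end{proof}

\section{Further discussion}

The fifth vector $v_5$ has so far served only to define the tensor product. We now use it to show that finite generation places no restriction on the corners of an algebra with finite spectra, apart from countable dimension. For algebras without involution, realizing a countably generated algebra as a corner of a finitely generated one is known as affinization; see \cite{Bell,BS}.

\begin{example}\label{ex:corner}
Let $\cK\ne0$, and let $\cB\subseteq B(\cK)$ be a self-adjoint operator algebra of at most countable dimension that has finite spectra. Choose projections $b_1,b_2,\ldots$ which span $\cB$. Let $q_k\in B(\cH_k)$ be the projection onto the line through $v_5^{(k)}\otimes v_5^{(k+1)}\otimes\cdots$, so that $q_k=e_5^{(k)}\otimes q_{k+1}$. On $\cH_k\otimes\cK$ put $\widetilde P_i^{(k)}=P_i^{(k)}\otimes1$ for $i=1,2,3$, and
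\[
\widetilde P_4^{(k)}=P_4^{(k)}\otimes1+\sum_{j=k}^\infty e_4^{(k)}\otimes\cdots\otimes e_4^{(j-1)}\otimes q_j\otimes b_j .
\]
This is again a sum of mutually orthogonal projections, and
\begin{equation}\label{rec2}
\widetilde P_4^{(k)}=\sum_{i=1}^4e_i^{(k)}\otimes\widetilde P_i^{(k+1)}+e_5^{(k)}\otimes q_{k+1}\otimes b_k .
\end{equation}
Let $\widetilde\cA$ be the self-adjoint operator algebra generated by $\widetilde P_1^{(1)},\ldots,\widetilde P_4^{(1)}$.
\end{example}

\begin{thm}\label{thm:corner}
The algebra $\widetilde\cA$ of Example \ref{ex:corner} has finite spectra. It contains the projection $q=q_1\otimes1$, and $q\widetilde\cA q=q_1\otimes\cB\cong\cB$.
\end{thm}

We use the following theorem of Amitsur \cite{Amitsur}: if an algebra over an uncountable field is algebraic, then so is every algebra of square matrices over it.

\begin{proof}
Put
\[
\widetilde S_k=\Span\{1,\widetilde P_1^{(k)},\ldots,\widetilde P_4^{(k)}\}+q_k\otimes\cB,\qquad
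\widetilde L_k=M_{r_k}\otimes\widetilde S_k .
\]
By (\ref{rec2}), we have $\widetilde S_k\subseteq B(\cE_k)\otimes\widetilde S_{k+1}$, and for $b\in\cB$,
\begin{equation}\label{absorb}
\widetilde P_4^{(k)}(q_k\otimes b)=q_k\otimes b_kb,\qquad
(q_k\otimes b)\widetilde P_4^{(k)}=q_k\otimes bb_k .
\end{equation}
So $\CC\widetilde P_4^{(k)}+q_k\otimes\cB$ is an algebra. The other spanning elements of $\widetilde S_k$ act on $\cE_k$ only. As in (\ref{product}), we get $\widetilde L_k\subseteq\widetilde L_k\widetilde L_k\subseteq\widetilde L_{k+1}$, and hence $\widetilde\cA\subseteq\bigcup_k\widetilde L_k$.

Conversely, the induction used for (\ref{union}) shows that $\widetilde\cA$ contains $M_{r_k}\otimes1$ and $M_{r_k}\otimes\widetilde P_i^{(k)}$ for all $k$ and $i$. By (\ref{rec2}) it contains $1\otimes q_k\otimes b_k$. Write $q_1=f_k\otimes q_k$, where $f_k\in M_{r_k}$ is a projection of rank one. Multiplying by $f_k\otimes1$ gives $q_1\otimes b_k\in\widetilde\cA$ for every $k$, so $q_1\otimes\cB\subseteq\widetilde\cA$. Multiplying this on both sides by $M_{r_k}\otimes1$ gives $M_{r_k}\otimes q_k\otimes\cB\subseteq\widetilde\cA$. Therefore $\widetilde\cA=\bigcup_k\widetilde L_k$.

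Since $q_k$ has rank one, (\ref{absorb}) shows that $(q_k\otimes1)\widetilde S_k(q_k\otimes1)=q_k\otimes\cB$. Thus $q\widetilde L_kq=q_1\otimes\cB$ for all $k$, which proves the statement about the corner.

Finally, a self-adjoint $T\in\widetilde L_k$ can be written as
\[
T=A_0\otimes1+\sum_{i=1}^4A_i\otimes\widetilde P_i^{(k)}+Z,
\]
where $A_i\in M_{r_k}$ and $Z\in M_{r_k}\otimes q_k\otimes\cB$ are self-adjoint. By (\ref{rec2}), Lemma \ref{lem:split} applies to $T$ with
\[
T_i=A_4\otimes e_i^{(k)}\otimes\widetilde P_i^{(k+1)}\quad(i\le4),\qquad
T_5=A_4\otimes q_k\otimes b_k+Z .
\]
For $i\le4$ the operator $H\otimes1+T_i$ has finite spectrum, as before. The operator $H\otimes1+T_5$ is a square matrix over $\CC1+q_{k+1}\otimes\cB\cong\CC\oplus\cB$. This algebra is algebraic by the remarks in the introduction. By Amitsur's theorem $H\otimes1+T_5$ is algebraic, so its spectrum is finite too. Hence $\spec(T)$ is finite.
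\end{proof}

The algebra of Example \ref{ex:main} has no nonzero finite-dimensional representation. One might hope for a positive answer to Kadison's problem when such representations separate the elements. Truncating the construction rules this out.

\begin{thm}\label{thm:matrices}
There are quadruples $\underline Y^{[\nu]}$ of projection matrices, for $\nu\in\NN$, which generate full matrix algebras of unbounded size and have the following property. For every self-adjoint noncommutative polynomial $f$ in four self-adjoint variables, the set $\bigcup_\nu\spec f(\underline Y^{[\nu]})$ is finite. Hence $\bigoplus_\nu\underline Y^{[\nu]}$ generates a subalgebra of a product of matrix algebras for which $(a)$ holds and $(b)$ fails.
\end{thm}

\begin{proof}
For $k\le\nu$ define projections on $\cE_k\otimes\cdots\otimes\cE_\nu$ by $Y_i^{(k,\nu)}=p_i^{(k)}\otimes1$ for $i=1,2,3$, and
\[
Y_4^{(\nu,\nu)}=0,\qquad Y_4^{(k,\nu)}=\sum_{i=1}^4e_i^{(k)}\otimes Y_i^{(k+1,\nu)}\quad(k<\nu).
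\]
Put $\underline Y^{[\nu]}=(Y_1^{(1,\nu)},\ldots,Y_4^{(1,\nu)})$. The induction used for (\ref{union}) shows that this quadruple generates $M_{r_{\nu+1}}$.

Given $f$, choose $k$ with $\deg f\le2^{k-1}$. The rewriting of products in (\ref{product}) uses only the recursion (\ref{rec}), matrix multiplication, and the fact that the fourth generator is idempotent. Applying it $k-1$ times gives matrices $A_0,\ldots,A_4\in M_{r_k}$, independent of $\nu$, such that
\[
f(\underline Y^{[\nu]})=A_0\otimes1+\sum_{i=1}^4A_i\otimes Y_i^{(k,\nu)}\qquad(\nu>k).
\]
We may again take the $A_i$ self-adjoint. By Lemma \ref{lem:split}, the spectra of all these matrices lie in the finite set on the right-hand side of (\ref{bound}). The indices $\nu\le k$ contribute finitely many further points.
\end{proof}

Our results concern the algebras themselves and leave their norm closures unexamined. A positive answer to Kadison's problem would have made every such closure approximately finite-dimensional. We do not know whether this weaker conclusion still holds.

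\begin{openproblem}
Let $\cA$ be a finitely generated self-adjoint operator algebra. Does condition $(a)$ imply condition $(b')$?
\begin{enumerate}
\item[$(a)$] Every self-adjoint operator in $\cA$ has finite spectrum.
\item[$(b')$] The norm closure of $\cA$ is the closure of an increasing union of finite-dimensional $C^*$-algebras.
\end{enumerate}
\end{openproblem}

\begin{thebibliography}{99}

\bibitem{Amitsur} S. A. Amitsur, \emph{Algebras over infinite fields}, Proc. Amer. Math. Soc. \textbf{7} (1956), 35--48.

\bibitem{Bartholdi} L. Bartholdi, \emph{Branch rings, thinned rings, tree enveloping rings}, Israel J. Math. \textbf{154} (2006), 93--139.

\bibitem{Bell} J. P. Bell, \emph{Examples in finite Gelfand--Kirillov dimension}, J. Algebra \textbf{263} (2003), 159--175.

\bibitem{BS} J. P. Bell and L. W. Small, \emph{A question of Kaplansky}, J. Algebra \textbf{258} (2002), 386--388.

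\bibitem{Ge} L. Ge, \emph{On ``Problems on von Neumann algebras by R. Kadison, 1967''}, Acta Math. Sin. (Engl. Ser.) \textbf{19} (2003), 619--624.

\bibitem{Golod} E. S. Golod, \emph{On nil-algebras and finitely approximable $p$-groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964), 273--276.

\bibitem{Grigorchuk} R. I. Grigorchuk, \emph{On Burnside's problem on periodic groups}, Funct. Anal. Appl. \textbf{14} (1980), 41--43.

\bibitem{Halmos} P. R. Halmos, \emph{Two subspaces}, Trans. Amer. Math. Soc. \textbf{144} (1969), 381--389.

\bibitem{Herrmann} C. Herrmann, \emph{Direct finiteness of representable regular rings with involution: A counterexample}, arXiv:2408.16437 (withdrawn).

\bibitem{Kaplansky} I. Kaplansky, \emph{Topological representation of algebras. II}, Trans. Amer. Math. Soc. \textbf{68} (1950), 62--75.

\bibitem{LYYZ} H. Liang, S. Yan, J. Yang and L. Zhi, \emph{The non-Archimedean Nirgendsnegativsemidefinitheitsstellensatz is not true}, arXiv preprint, 2023.

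\bibitem{Mori} M. Mori, \emph{On regular $*$-algebras of bounded linear operators: A new approach towards a theory of noncommutative Boolean algebras}, Tohoku Math. J. (2) \textbf{75} (2023), 423--463.

\bibitem{OpenAI} OpenAI, \emph{A counterexample to Kurosh's division-ring problem}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{Rosset} S. Rosset, \emph{A new proof of the Amitsur--Levitski identity}, Israel J. Math. \textbf{23} (1976), 187--188.

\bibitem{ST} Z. Sz\H{u}cs and B. Tak\'acs, \emph{Hermitian and algebraic $*$-algebras, representable extensions of positive functionals}, Studia Math. \textbf{256} (2021), 311--343.

\bibitem{YHF} B. Yang, C. Hou and X. Fang, \emph{Kadison's open problem and $R^*$-algebras}, arXiv:2611.20690, 2026.

\end{thebibliography}

\end{document}
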